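\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\T{\mathbb T}\def\N{\mathbb N}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\Op{\operatorname{Op}}\def\Sp{\operatorname{Sp}}

\title{Quantum unique ergodicity for cat maps outside\\ a subpolynomial set of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\in\Sp(2g,\Z)$. We consider the inverse Planck constants $N\le x$ for which the quantisation of $A$ has an eigenfunction that is far from equidistributed. Kurlberg and Rudnick proved that there are $o(x)$ such $N$ when $g=1$ and $A$ is hyperbolic, and Kurlberg, Ostafe, Rudnick and Shparlinski extended this to a class of matrices in higher dimensions. We prove that there are only $x^{o(1)}$. This holds in every dimension under the sole hypothesis that no power of $A$ preserves a non-zero rational isotropic subspace. If the hypothesis fails then every $N$ is exceptional. The same bound holds for quasimodes of width $(\log N)^{-1-\delta}$.
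\end{abstract}

\section{Introduction}

A basic question of Quantum Chaos is whether all the eigenfunctions of a classically chaotic system equidistribute in phase space as Planck's constant tends to zero. This property is called quantum unique ergodicity. A standard model for it is the quantised cat map of Hannay and Berry \cite{HB}, in which the classical system is a linear automorphism of a torus and Planck's constant is $1/N$ for an integer $N$. In this model the answer depends on $N$. For hyperbolic maps of $\T^2$ it is positive along a set of $N$ of density one \cite{KR}, and negative along a certain infinite sequence \cite{FND}. This leaves the problem of how large the exceptional set is. We show that its growth exponent is zero: it has $x^{o(1)}$ elements up to $x$. The proof works in all dimensions, and goes through a theorem on short time averages of quantum observables.

The rest of the introduction sets up the model and states this theorem. Section \ref{sec:que} reviews earlier work and deduces the result on eigenfunctions, which is Theorem \ref{thm:que}. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. Section \ref{sec:quasi} treats quasimodes and perturbations.

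\subsection{Background from quantum mechanics on the torus}

We follow the conventions of \cite{KR,KORS}. Write $\T=\R/\Z$ and $e(\xi)=e^{2\pi i\xi}$. For row vectors $m=(m_1,m_2)$ and $n=(n_1,n_2)$ in $\Q^g\times\Q^g$ let
$$\omega(m,n)=m_1\cdot n_2-m_2\cdot n_1 .$$
The group $\Sp(2g,\Z)$ consists of the integer matrices preserving $\omega$. For $N\ge1$ the space of states is $\cH_N=L^2((\Z/N\Z)^g)$. Each $n\in\Z^{2g}$ gives a unitary operator
$$(T_N(n)\psi)(y)=e\Big(\frac{n_1\cdot n_2}{2N}+\frac{n_2\cdot y}{N}\Big)\psi(y+n_1).$$
These operators satisfy
\begin{equation}\label{eq:weyl}
T_N(m)T_N(n)=e\Big(\frac{\omega(m,n)}{2N}\Big)T_N(m+n),\qquad T_N(n)^*=T_N(-n).
\end{equation}
The quantisation of $f\in C^\infty(\T^{2g})$ is $\Op_N(f)=\sum_n\widehat f(n)T_N(n)$. If $A\in\Sp(2g,\Z)$ is congruent to the identity modulo $2$, then there is a unitary operator $U_N$, unique up to a phase, with
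\begin{equation}\label{eq:egorov}
U_N^{-1}T_N(n)U_N=T_N(nA)\qquad(n\in\Z^{2g}).
\end{equation}
This is the quantised cat map. The parity condition is assumed whenever $U_N$ appears, and serves only to guarantee its existence.

A subspace of $\Q^{2g}$ is \emph{isotropic} if $\omega$ vanishes on it. We call $A$ \emph{anisotropic} if no power $A^k$ with $k\ge1$ preserves a non-zero isotropic subspace of $\Q^{2g}$. For $g=1$ this says exactly that $A$ is hyperbolic. For $g\ge2$ an anisotropic matrix may have repeated eigenvalues or eigenvalues of modulus one.

\subsection{Statement of Theorem \ref{thm:main}}

For $n\in\Z^{2g}$ and a positive integer $H$ define
$$\cA_N(n,H)=\max_{\vartheta\in\T}\Big\|\frac1H\sum_{i=1}^{H}e(-i\vartheta)\,T_N(nA^i)\Big\|,$$
where the norm is the operator norm on $\cH_N$. By \eqref{eq:egorov}, this bounds the time average of the observable $T_N(n)$ in every initial state at once.

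\begin{thm}\label{thm:main}
Let $A\in\Sp(2g,\Z)$ be anisotropic, let $n\in\Z^{2g}\setminus\{0\}$, and let $\epsilon,\delta\in(0,1)$. There is a constant $C=C(g,\epsilon)$ such that, for all sufficiently large $x$, the number of $N\le x$ for which
$$\cA_N(n,H)\ge\epsilon\quad\text{for some }H\ge(\log N)^{1+\delta}$$
is at most
$$\exp\Big(\frac{\log x\,(\log\log\log x)^{C}}{\log\log x}\Big).$$
\end{thm}

\begin{remark}
The exponent $1+\delta$ cannot be replaced by $1$. A wave packet centred at the origin stays concentrated there for a time proportional to $\log N$ (see \cite{BonDB}), so its average over time $\log N$ is not equidistributed.
\end{remark}

\begin{remark}
The proof does not use the order of $A$ modulo $N$, or any sum-product estimate. From a state with a large time average we construct a positive definite function on $\Z$ whose \emph{argument} at $j$ is the commutator phase $-2\pi\omega(n,nA^j)/N$. Such a function can be specified to high accuracy with $o(\log x)$ bits. Consequently the exceptional moduli fall into $x^{o(1)}$ classes, and two moduli in one class have nearly the same phases along a large Bohr set. We then show that this forces all the moduli in a class to divide one of $x^{o(1)}$ integers of moderate size.

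Several ingredients adapt known ideas. Lemma \ref{lem:sample} is Maurey's empirical method \cite{Pis}. Lemma \ref{lem:bohr} is an iteration of Chang's lemma \cite{Cha}, in the spirit of arithmetic regularity \cite{Gre} and $L^p$ almost-periodicity \cite{CLS}. Section \ref{sec:rational} is related to Konyagin's method \cite{Kon}, in which short integer relations found by the pigeonhole principle are applied to small residues of a geometric progression.
\end{remark}

\noindent\textbf{Notation.} The statements $X\ll Y$ and $X=O(Y)$ both mean $|X|\le cY$ for a constant $c$. In Section \ref{Proof-start}, implied constants and the rate in $o(1)$ may depend on $A,n,\epsilon,\delta$ and on nothing else. We write $\|\xi\|_\T$ for the distance from $\xi$ to $\Z$, and $\widehat\sigma(j)=\int e(j\xi)\,d\sigma(\xi)$ for a measure $\sigma$ on $\T$. For $B\subset\Z$, the set $hB$ is the $h$-fold sumset $B+\dots+B$.

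\section{Applications to quantum unique ergodicity}\label{sec:que}

\subsection{Background}

For $f\in C^\infty(\T^{2g})$ let
$$\cD_N(f)=\max_{\psi,\psi'}\Big|\langle\Op_N(f)\psi,\psi'\rangle-\langle\psi,\psi'\rangle\int_{\T^{2g}}f\Big|,$$
where $\psi$ and $\psi'$ range over the unit eigenfunctions of $U_N$. Quantum unique ergodicity holds along a set of integers if $\cD_N(f)\to0$ along that set for every $f$.

Suppose first that $g=1$ and $A$ is hyperbolic. Bouzouina and De Bi\`evre \cite{BDB} proved that most members of any eigenbasis equidistribute. Kurlberg and Rudnick \cite{KR} proved that $\cD_N(f)\to0$ along a set of density one. Bourgain \cite{Bou} obtained a power rate of decay along such a set, and Ostafe, Shparlinski and Voloch \cite{OSV} obtained the rate $N^{-1/60+o(1)}$. On the other hand, Faure, Nonnenmacher and De Bi\`evre \cite{FND} found an infinite sequence of $N$, for which $A$ has order $O(\log N)$ modulo $N$, and eigenfunctions along it that place half of their mass on a periodic orbit.

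For $g\ge2$, Kelmer \cite{Kel} showed that an invariant rational isotropic subspace produces eigenfunctions that do not equidistribute. In the positive direction there is the following theorem of Kurlberg, Ostafe, Rudnick and Shparlinski.

\begin{thm}[{\cite{KORS}}]\label{thm:kors}
Suppose that the characteristic polynomial of $A$ is separable, that no eigenvalue and no quotient of distinct eigenvalues is a root of unity, and that $A$ preserves no non-zero rational isotropic subspace. Then there is a set of integers of density one along which $\cD_N(f)\to0$ for every smooth $f$.
\end{thm}

Bhakta and Shparlinski \cite{BS} give power rates along the powers of a suitable prime. These density one and prime power results all rely on $A$ having large order modulo $N$, or modulo a prime factor of $N$. We know of no published bound $O(x^{1-c})$ for the number of exceptional $N\le x$, even for $g=1$.

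\subsection{Applications}

Theorem \ref{thm:main} gives a dichotomy covering every quantised cat map.

\begin{thm}\label{thm:que}
Let $A\in\Sp(2g,\Z)$ be congruent to the identity modulo $2$.
\begin{enumerate}
\item If $A$ is anisotropic, then there is a set $\cE\subset\N$ with
\begin{equation}\label{eq:size}
\#(\cE\cap[1,x])\le\exp\Big(\frac{\log x}{(\log\log x)^{1-o(1)}}\Big)=x^{o(1)}
\end{equation}
such that $\cD_N(f)\to0$ for every $f\in C^\infty(\T^{2g})$ as $N\to\infty$ outside $\cE$.
\item If $A$ is not anisotropic, then there is a trigonometric polynomial $f$ with $\cD_N(f)\ge1$ for every $N$.
\end{enumerate}
\end{thm}

Statement 1 contains Theorem \ref{thm:kors}, because under the hypotheses of that theorem $\Q[A^k]=\Q[A]$ for all $k\geq 1$, and so $A$ is anisotropic. Statement 2 is essentially due to Kelmer \cite{Kel}. We include a proof in order to cover powers of $A$.

\begin{proof}
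\textbf{The anisotropic case.} Let $\cE_k$ be the set of $N\ge3$ such that $\cA_N(n,H)\ge1/k$ for some $0<|n|\le k$ and some $H\ge(\log N)^{1+1/k}$. These sets increase with $k$. By Theorem \ref{thm:main} there are $x_2<x_3<\cdots$, tending to infinity, such that
$$\#(\cE_k\cap[1,x])\le\exp\big(\log x/(\log\log x)^{1-1/k}\big)\qquad(x\ge x_k).$$
Let $\cE=\bigcup_{k\ge2}(\cE_k\cap[x_k,\infty))$. If $x_k\le x<x_{k+1}$ then $\cE\cap[1,x]\subset\cE_k$, which proves \eqref{eq:size}. If $N\notin\cE$ and $N\ge x_k$ then $N\notin\cE_k$. Hence, for all $n\ne0$ and $\delta>0$,
\begin{equation}\label{eq:good}
\sup_{H\ge(\log N)^{1+\delta}}\cA_N(n,H)\to0\qquad(N\to\infty,\ N\notin\cE).
\end{equation}
If $\psi,\psi'$ are unit eigenfunctions with eigenvalues $z,z'$, then \eqref{eq:egorov} gives
$$\langle T_N(nA^i)\psi,\psi'\rangle=(z/z')^i\langle T_N(n)\psi,\psi'\rangle .$$
So $|\langle T_N(n)\psi,\psi'\rangle|\le\cA_N(n,H)$ for every $H$. It follows that $\cD_N(f)\le\sum_{n\ne0}|\widehat f(n)|\cA_N(n,N)$. This tends to zero outside $\cE$ by \eqref{eq:good} and dominated convergence.

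\smallskip\noindent\textbf{The remaining case.} Let $V\ne0$ be a rational isotropic subspace with $VA^k=V$, and let $\Gamma=\{2m:m\in V\cap\Z^{2g}\}$. By \eqref{eq:weyl}, $T_N$ is a representation of $\Gamma$. For $n\in\Gamma$, the operator $T_N(n)$ is the identity if $n\equiv0\bmod N$, and has trace zero otherwise. Averaging over $\Gamma$ modulo $N$ shows that the space of $\Gamma$-invariant vectors is non-zero. It is preserved by $U_N^k$, so it contains a unit eigenvector $\varphi$ of $U_N^k$.

Fix $n\in\Gamma\setminus\{0\}$ and put $f(y)=(2k)^{-1}|\sum_{a=1}^{2k}e(an\cdot y)|^2$. Then $\int f=1$, $\Op_N(f)\ge0$ and $\Op_N(f)\varphi=2k\varphi$. Write $\varphi=\sum_i\varphi_i$ as a sum of eigenvectors of $U_N$ with distinct eigenvalues. These eigenvalues have the same $k$th power, so
$$\sum_i\langle\Op_N(f)\varphi_i,\varphi_i\rangle=\frac1k\sum_{l=0}^{k-1}\langle\Op_N(f)U_N^l\varphi,U_N^l\varphi\rangle\ge2 .$$
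Since $\sum_i\|\varphi_i\|^2=1$, some normalised $\varphi_i$ gives $\Op_N(f)$ expectation at least $2$.
\end{proof}

By \cite{FND}, the set $\cE$ cannot in general be finite. Theorem \ref{thm:que} determines its growth exponent. It does not identify the elements of $\cE$, and it gives no rate of decay for $\cD_N(f)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}\label{Proof-start}

Throughout this section $x$ is sufficiently large, and
$$L=\log x,\qquad \ell=\log\log L .$$

\subsection{Technical preliminaries}

We first make two reductions. We may discard the integers $N\le\exp(L/\log L)$. For the other $N\le x$, and any fixed $k$, the condition $H\ge(\log N)^{1+\delta}$ implies $\lfloor H/k\rfloor\ge L^{1+\delta/2}$. Now split the sum defining $\cA_N(n,H)$ into residue classes modulo $k$. If $\cA_N(n,H)\ge\epsilon$, then for some $0\le r<k$ the corresponding quantity for the matrix $A^k$, the vector $nA^{-r}$ and the time $\lfloor H/k\rfloor$ is at least $\epsilon/2$.

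We may therefore replace $A$ by a power, and it suffices to count the \emph{bad} integers: those $N\le x$ for which
$$\cA_N(n,H)\ge\epsilon/2\quad\text{for some }H\ge L^{1+\delta/2}.$$
By a suitable choice of the power, using Dirichlet's theorem for the eigenvalues of modulus one, we arrange that:
\begin{enumerate}
\item[(A1)] no quotient of distinct eigenvalues of $A$ is a root of unity;
\item[(A2)] every eigenvalue $\lambda$ satisfies $|\lambda|>2$, or $|\lambda|<1/2$, or both $|\lambda|=1$ and $|2-\lambda-\lambda^{-1}|\le1/2$.
\end{enumerate}
Let $\Lambda$ be the spectral radius of $A$. Define constants depending only on $g$ and $\epsilon$ by
$$\kappa_0=(\epsilon/4)^4,\quad\kappa_i=\kappa_{i-1}^3/9,\quad\kappa=\kappa_g/2,\quad h_*=\lceil4/\kappa\rceil,\quad C_0=8/\kappa+2,$$
and set
$$J=\lfloor L\exp(\ell^{C_0})\rfloor,\qquad K=\lceil(\log L)^5\rceil,\qquad\Theta=\frac{L\,\ell^{C_0}}{\log L}.$$
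Note that $J=L^{1+o(1)}$. We shall prove that there are $e^{O(\Theta)}$ bad integers. This gives Theorem \ref{thm:main} with $C=C_0+1$.

For $s\ge1$ let $Y_s=2-A^s-A^{-s}\in\Z[Y_1]$. Given positive integers $s_1,\dots,s_g$ and a set $I\subset\{1,\dots,g\}$, put
$$w_I=n\prod_{i\in I}(A^{s_i}-1),\qquad Y_I=\prod_{i\in I}Y_{s_i}.$$
Since $A$ preserves $\omega$,
\begin{equation}\label{eq:wI}
\omega(w_I,w_IA^j)=\omega(n,nY_IA^j)\qquad(j\in\Z).
\end{equation}

\begin{lemma}\label{lem:algebra}
The matrix $A$ is diagonalisable and has the following properties.
\begin{enumerate}
\item We have $\omega(n,nA^j)=\sum_\lambda\alpha_\lambda\lambda^j$, summed over the distinct eigenvalues of $A$, and $\alpha_\lambda\ne0$ for some $\lambda$ with $|\lambda|>2$.
\item For any $s_1,\dots,s_{g-1}\ge1$, the matrices $Y_I$ with $I\subset\{1,\dots,g-1\}$ span $\Q[Y_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
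If $V\subset\Q^{2g}$ is invariant then $V\cap V^\perp$ is invariant and isotropic, hence zero. So every invariant subspace has an invariant complement, and $A$ is diagonalisable over $\C$. No eigenvalue is a root of unity, since a rational fixed vector of $A^k$ would span an invariant isotropic line.

If $\omega(n,nA^j)$ vanished for all $j$, the vectors $nA^j$ would span an invariant isotropic subspace. So the set of $\lambda$ with $\alpha_\lambda\ne0$ is non-empty. It is Galois stable, because the sequence is rational. By Kronecker's theorem it contains an element of modulus greater than $1$, and by (A2) this modulus exceeds $2$.

By (A1), eigenvalues $\lambda,\mu$ of $A$ satisfy $\lambda^s+\lambda^{-s}=\mu^s+\mu^{-s}$ only if $\mu=\lambda^{\pm1}$. Thus all the $Y_s$ have the same number $r\le g$ of distinct eigenvalues, and $\Q[Y_s]=\Q[Y_1]$ has dimension $r$. Let $M_i$ be the span of the $Y_I$ with $I\subset\{1,\dots,i\}$, so that $M_0=\Q$ and $M_i=M_{i-1}+Y_{s_i}M_{i-1}$. If $M_i=M_{i-1}$ then $M_{i-1}\supset\Q[Y_{s_i}]=\Q[Y_1]$. Hence the dimension grows at each step until it reaches $r$.
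\end{proof}

Let
$$u=\Big\lfloor\frac{\log L}{4h_*\log\Lambda}\Big\rfloor,\qquad t_0=\Big\lfloor\frac{u}{1+3\log_2\Lambda}\Big\rfloor .$$
We call $(s_1,\dots,s_g)$ a \emph{shift vector} if $1\le s_i\le h_*$ for $i<g$, and $u\le s_g\le h_*u$. Sampling will give us phases to accuracy $L^{-1/2+o(1)}$. The next lemma improves this by a power of $L$, which is what Section \ref{sec:rational} requires.

\begin{lemma}\label{lem:amplify}
There are $q_0\in\N$ and $\beta\in(0,1/2)$, independent of $x$, such that the integer sequence
$$c(j)=q_0\,\omega(n,nY_1^{t_0}A^j)$$
has the following property. Let $(s_1,\dots,s_g)$ be a shift vector, let $\Delta\in\R$ and let $j\in\Z$. If
$$\|\Delta\,\omega(w_I,w_IA^j)\|_\T\le L^{-1/2}(\log L)^3\quad\text{for all }I\subset\{1,\dots,g\},$$
then $\|\Delta c(j)\|_\T\le L^{-1/2-\beta}$.
\end{lemma}

\begin{proof}
Write $\eta=L^{-1/2}(\log L)^3$ and $s=s_g$. By Lemma \ref{lem:algebra} we can choose a basis $\mathcal Y$ of $\Q[Y_1]$ among the $Y_I$ with $g\notin I$. Only finitely many bases occur, independently of $x$. Fix $q_0$ such that the $\Z$-span of each of them contains $q_0Y$ for all $Y\in\Z[Y_1]$.

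Consider the $\Q$-linear function $\phi(Y)=\Delta\,\omega(n,nYA^j)$ on $\Q[Y_1]$. By \eqref{eq:wI} there is a $\Q$-linear function $\phi_0:\Q[Y_1]\to\R$ with $\phi_0(Y)\equiv\phi(Y)\bmod1$ and $|\phi_0(Y)|\le\eta$ for $Y\in\mathcal Y$. Then
\begin{equation}\label{eq:integral}
\phi(Y)-\phi_0(Y)\in q_0^{-1}\Z\qquad(Y\in\Z[Y_1]).
\end{equation}
The algebra homomorphisms $\chi:\Q[Y_1]\to\C$ are given by $\chi(Y_a)=2-\lambda^a-\lambda^{-a}$ for the eigenvalues $\lambda$ of $A$. They form a basis for the $\Q$-linear functions $\Q[Y_1]\to\C$. Hence $\phi_0=\sum_\chi a_\chi\chi$ with $a_\chi\ll\eta$.

Let $Y\in\mathcal Y$. Since $\Lambda^s\le L^{1/4}$, we have $\phi_0(Y_sY)\ll\eta L^{1/4}=o(1)$. By hypothesis $\phi(Y_sY)$ is congruent modulo $1$ to a number $\eta'$ with $|\eta'|\le\eta$. By \eqref{eq:integral}, $\eta'-\phi_0(Y_sY)$ lies in $q_0^{-1}\Z$. It is also $o(1)$, so it is zero. Thus the linear function $Y\mapsto\phi_0(Y_sY)$ is bounded by $\eta$ on $\mathcal Y$, and so
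$$a_\chi\,\chi(Y_s)\ll\eta\quad\text{for every }\chi .$$

If $\chi$ comes from an eigenvalue off the unit circle, then $|\chi(Y_s)|\ge2^u-3$ and $|\chi(Y_1)|\le\Lambda^3$. Therefore $a_\chi\chi(Y_1)^{t_0}\ll\eta2^{-u}\Lambda^{3t_0}\le\eta2^{-t_0}$. For the other $\chi$ the same bound follows from $|\chi(Y_1)|\le1/2$. By \eqref{eq:integral},
$$\|\Delta c(j)\|_\T\le q_0|\phi_0(Y_1^{t_0})|\ll\eta2^{-t_0}.$$
As $t_0\gg\log L$, this proves the lemma.
\end{proof}

From now on $c$ and $\beta$ are as in Lemma \ref{lem:amplify}. The next two lemmas concern arbitrary probability measures on $\T$.

\begin{lemma}\label{lem:sample}
There is a set $\mathcal P$ of $e^{O(\Theta)}$ functions $\Z\to\C$ such that, for every probability measure $\sigma$ on $\T$, some $P\in\mathcal P$ satisfies
$$|\widehat\sigma(j)-P(j)|\le L^{-1/2}(\log L)^2\qquad(|j|\le J).$$
\end{lemma}

\begin{proof}
Let $M=\lceil L/(\log L)^2\rceil$, and sample $\xi_1,\dots,\xi_M$ independently from $\sigma$. Apply Hoeffding's inequality \cite{Hoe} to real and imaginary parts. For each $j$, the probability that $M^{-1}\sum_ie(j\xi_i)$ differs from $\widehat\sigma(j)$ by more than $\frac12L^{-1/2}(\log L)^2$ is at most $4\exp(-(\log L)^2/32)=o(1/J)$. So some sample works for all $|j|\le J$. Rounding each $\xi_i$ to a multiple of $J^{-2}$ adds an error of at most $\pi/J$, and leaves at most $J^{2M}=e^{O(L/\log L)}$ possible functions.
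\end{proof}

Let $\Omega=\{\xi\in\T:\|\xi\|_\T\le1/(KJ)\}$. We call a set $B\subset\Z$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
0\in B=-B,\qquad KB\subset[-J,J],\qquad|B|^2\ge KL\,|KB| .
\end{equation}
In particular an admissible set satisfies $KL\le|B|\le3J$ and $B\subset[-J/K,J/K]$.

We use Chang's lemma \cite{Cha} in the following form. If $S\subset\Z/Q\Z$ is non-empty and $0<\tau\le1$, then there is a set $\Gamma\subset Q^{-1}\Z/\Z$ with $|\Gamma|\ll\tau^{-2}\log(2Q/|S|)$ such that every $\xi\in Q^{-1}\Z/\Z$ with $|\sum_{j\in S}e(j\xi)|\ge\tau|S|$ is a combination of the elements of $\Gamma$ with coefficients in $\{0,\pm1\}$.

\begin{lemma}\label{lem:bohr}
There is a family $\mathcal B$ of $e^{O(\Theta)}$ admissible sets with the following property. If $\sigma$ is a probability measure on $\T$ with $\sigma(\Omega)\ge\kappa$, and
$$Z=\{j\in\Z:|j|\le J,\ |\widehat\sigma(j)|<\kappa/4\},$$
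then $|KB\cap Z|\le L/K$ for some $B\in\mathcal B$.
\end{lemma}

\begin{proof}
Fix a prime $Q\in[100J/\kappa,200J/\kappa]$ and put $p_i=\ell^{2i+2}$. We construct sets $\emptyset=\Gamma_0\subset\Gamma_1\subset\cdots$ in $Q^{-1}\Z/\Z$. Given $\Gamma_i$, let $\rho_i=1/(10|\Gamma_i|+10)$ and
$$D_i=\{j\in\Z:|j|\le J,\ \|\gamma j\|_\T\le\rho_i\text{ for all }\gamma\in\Gamma_i\}.$$
We stop if $|D_i\cap Z|\le e^{-p_i}J$.

Otherwise let $f_i(\xi)$ be the average of $\cos(2\pi j\xi)$ over $j\in D_i\cap Z$. By the definition of $Z$ we have $\int f_i\,d\sigma\le\kappa/4$. Since $f_i\ge3/4$ on $\Omega$, the integral of $f_i$ over the complement of $\Omega$ is at most $-\kappa/2$. Hence the set $S_i=\{\xi:f_i(\xi)\le-\kappa/4\}$ satisfies $\sigma(S_i)\ge\kappa/4$.

If $\xi\in S_i$ and $\xi'$ is a nearest point of $Q^{-1}\Z/\Z$, then $|f_i(\xi')|\ge\kappa/4-\pi J/Q\ge\kappa/5$. By Chang's lemma we can add $O(p_i)$ elements to $\Gamma_i$, forming $\Gamma_{i+1}$, so that every such $\xi'$ is a $\{0,\pm1\}$-combination of elements of $\Gamma_{i+1}$. For $i'>i$, $j\in D_{i'}$ and $\xi\in S_i$ we then have
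$$\|j\xi\|_\T\le\frac1{10}+\frac J{2Q}<\frac14 .$$
So $f_{i'}>0$ on $S_i$, and the sets $S_i$ are pairwise disjoint. The process therefore stops at some $i\le4/\kappa$. Writing $p=p_i$ and $k=|\Gamma_i|$, we have
$$\ell^2\le p\le\ell^{C_0},\qquad k+1\ll p/\ell^2,\qquad|D_i\cap Z|\le e^{-p}J .$$

We now thin out $D_i$. Let $\rho=e^{p/2}L/J$, so that $1/Q\le\rho<1/2$. For $\theta\in Q^{-1}\Z/\Z$ put $D=\{j\in D_i:\|\theta j\|_\T\le\rho\}$. If $\theta$ is chosen uniformly at random, each non-zero $j\in D_i$ lies in $D$ with probability at most $3\rho$. Also $0\notin Z$. By Markov's inequality we can fix $\theta$ such that
$$|D\cap Z|\le9e^{-p/2}L\le L/K,\qquad|D|\le21e^{p/2}L .$$
Define
$$B=\{j\in\Z:|j|\le J/K,\ \|\theta j\|_\T\le\rho/K,\ \|\gamma j\|_\T\le\rho_i/K\text{ for all }\gamma\in\Gamma_i\}.$$
Then $KB\subset D$. Partition $\T^{k+1}$ into $\lceil K/\rho\rceil\lceil K/\rho_i\rceil^k$ equal boxes, and apply the pigeonhole principle to the points $(\theta j,(\gamma j)_{\gamma\in\Gamma_i})$ with $0\le j\le J/K$. Taking differences within the most popular box gives
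$$|B|\ge\frac JK\cdot\frac\rho{2K}\Big(\frac{\rho_i}{2K}\Big)^k=L\exp\Big(\frac p2-O((k+1)\ell)\Big)\ge Le^{2p/5}.$$
Thus $|B|^2/(L|KB|)\ge e^{3p/10}/21\ge K$, and $B$ is admissible. Finally, $B$ is determined by $\Gamma_i$ and $\theta$, for which there are $\exp(O(\ell^{C_0}\log J))$ choices.
\end{proof}

We also need a divisor bound.

\begin{lemma}\label{lem:divisor}
A non-zero integer of absolute value $e^{O(J)}$ has $e^{O(\Theta)}$ divisors in $[1,x]$.
\end{lemma}

\begin{proof}
There are at most $(2L)^{\sqrt L}$ choices for the part of the divisor composed of primes up to $\sqrt L$. The remaining part is a product of at most $m=\lceil2L/\log L\rceil$ primes, taken with repetition from a set of size $O(J)$. The number of such products is at most $\binom{O(J)+m}{m}=\exp(O(m\log(J/m)))=e^{O(\Theta)}$.
\end{proof}

\subsection{Rational sequences that are small on an admissible set}\label{sec:rational}

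This subsection proves the arithmetic part of the theorem.

\begin{prop}\label{prop:list}
For every admissible $B$ there is a set $\mathcal G(B)$ of $e^{O(\Theta)}$ non-zero integers, each of absolute value $e^{O(J)}$, with the following property. If $\Delta$ is a rational number with denominator at most $x^2$, and
\begin{equation}\label{eq:small}
\|\Delta c(j)\|_\T\le L^{-1/2-\beta}\qquad(j\in KB),
\end{equation}
then $\Delta b\in\Z$ for some $b\in\mathcal G(B)$.
\end{prop}

Fix such $B$ and $\Delta$, and let $q\le e^{2L}$ be the denominator of $\Delta$. For $j\in\Z$ let $y(j)\in[-1/2,1/2)$ be congruent to $\Delta c(j)$ modulo $1$. By \eqref{eq:small},
\begin{equation}\label{eq:l2}
\sum_{j\in KB}y(j)^2\le3JL^{-1-2\beta}\le L^{-\beta}.
\end{equation}

A Laurent polynomial $F=\sum_aF_az^a$ acts on sequences by $(Fv)(j)=\sum_aF_av(j+a)$. We identify $F$ with its vector of coefficients, and write $\widehat F(\xi)=F(e(\xi))$. A \emph{sign polynomial} on a set is a non-zero $F$ supported on that set with coefficients in $\{0,\pm1\}$. Our aim is to annihilate $y$ by a product of sign polynomials taken from a short list.

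For a real sequence $v$, let $v[j]=(v(j+a))_{a\in B}\in\R^B$, and define
$$\|v\|_{(h)}=\max_{j\in hB}\|v[j]\|_2,\qquad V_h(v)=\operatorname{span}\{v[j]:j\in hB\}.$$
We write $P_V$ for the orthogonal projection onto a subspace $V$.

\begin{lemma}\label{lem:rank}
Let $v=Gy$ with $G\in\Z[z,z^{-1}]$, and let $s>0$. If $\|v\|_{(h)}\le e^{-s}$, then $\dim V_h(v)\le4gL/s$.
\end{lemma}

\begin{proof}
Let $d=\dim V_h(v)$, and take a non-zero $d\times d$ minor of the matrix $(v(j+a))_{j\in hB,\,a\in B}$. By Hadamard's inequality it has absolute value at most $e^{-sd}$. It also has the form $\det(\Delta M+M')$, where $M'$ is an integer matrix and $M$ is a submatrix of $((Gc)(j+a))$. The integer sequence $Gc$ is a linear combination of at most $2g$ exponentials, so $M$ has rank at most $2g$. The minor is therefore an integer polynomial in $\Delta$ of degree at most $2g$, and its absolute value is at least $q^{-2g}\ge e^{-4gL}$.
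\end{proof}

\begin{lemma}\label{lem:pigeon}
Let $B'\subset B$ and $t\ge(\log L)^2$. Let $P$ be a linear map of norm at most $1$ from $\R^{B'}$ to a Euclidean space of real dimension $d$. If $|B'|>3dt$, then $\|PF\|_2\le e^{-t}$ for some sign polynomial $F$ on $B'$.
\end{lemma}

\begin{proof}
The image of $\{0,1\}^{B'}$ lies in a ball of radius $|B|^{1/2}$. An $e^{-t}$-separated subset of this ball has at most $(1+2|B|^{1/2}e^t)^d\le e^{2dt}<2^{|B'|}$ points. So two distinct vectors of $\{0,1\}^{B'}$ have images within $e^{-t}$ of each other. Take $F$ to be their difference.
\end{proof}

Applying Lemma \ref{lem:pigeon} directly to $V_{K-1}(y)$ would leave at least a power of $x$ possibilities for $F$, which is too many. In the next lemma we instead choose $F$ using only the approximate location of the frequencies of $y$.

\begin{lemma}\label{lem:first}
There is a set $\mathcal F$ of $e^{O(\Theta)}$ sign polynomials on $B$, independent of $\Delta$, such that some $F\in\mathcal F$ satisfies
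$$\|Fy\|_{(\lfloor K/2\rfloor)}\le\exp(-(\log L)^4).$$
\end{lemma}

\begin{proof}
Put $m=\lceil2(\log L)^4\rceil$ and $V=V_{K-1}(y)$. By \eqref{eq:l2} and Lemma \ref{lem:rank},
$$\dim V\le d:=\lceil8gL/(\beta\log L)\rceil .$$
Let $P=(P_{ab})_{a,b\in B}$ be the matrix of $P_V$, acting on $\C^B$. Let $e_\xi=|B|^{-1/2}(e(a\xi))_{a\in B}$.

\smallskip\noindent\emph{Step 1: a polynomial that fixes $y$.} Define
$$\Phi=\frac1{|B|}\sum_{a,b\in B}P_{ab}z^{b-a}.$$
It is supported on $2B$, and $\widehat\Phi(\xi)=\|Pe_\xi\|_2^2\in[0,1]$. If $j\in(K-2)B$ and $a\in B$, then $y[j-a]\in V$, so $y(j)=\sum_bP_{ab}y(j-a+b)$. Averaging over $a$ shows that $y=\Phi y$ on $(K-2)B$. By induction, $y=\Phi^my$ on $(K-2m)B$. For any $F$ supported on $B$, the Cauchy--Schwarz inequality and \eqref{eq:l2} now give
\begin{equation}\label{eq:Fy}
|(Fy)(j)|=|(F\Phi^my)(j)|\le\|F\Phi^m\|_2\qquad(j\in(K-2m-1)B).
\end{equation}

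\smallskip\noindent\emph{Step 2: a majorant from a short list.} Start with the subspace $E=0$ of $\C^B$. As long as there is some $\xi\in J^{-1}\Z/\Z$ with $\|Pe_\xi\|_2\ge1/2$ and $\|P_Ee_\xi\|_2\le1/4$, adjoin $e_\xi$ to $E$. The normalisations of the successive vectors $e_\xi-P_Ee_\xi$ are orthonormal, and their images under $P$ have norm at least $1/4$. Since $P$ has trace at most $d$, the process ends after at most $16d$ steps. The number of possibilities for the final space $E$ is therefore at most
$$\sum_{i\le16d}\binom Ji\le\Big(\frac{eJ}{16d}\Big)^{16d}=e^{O(\Theta)}.$$

Let $\Psi$ be the Laurent polynomial, supported on $2B$, with $\widehat\Psi(\xi)=25\|P_Ee_\xi\|_2^2$. Suppose that $\widehat\Phi(\xi)\ge1/2$, and let $\xi'$ be a nearest point of $J^{-1}\Z/\Z$. Then $\|e_\xi-e_{\xi'}\|_2\le\pi/K$, so $\|Pe_{\xi'}\|_2\ge1/2$. Since the process has ended, $\|P_Ee_{\xi'}\|_2>1/4$, and hence $\widehat\Psi(\xi)\ge1$. It follows that $\widehat\Phi^m\le\widehat\Psi^m+2^{-m}$ on $\T$. By Parseval's identity,
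\begin{equation}\label{eq:majorant}
\|F\Phi^m\|_2\le\|F\Psi^m\|_2+2^{-m}\|F\|_2 .
\end{equation}

\smallskip\noindent\emph{Step 3: choosing $F$ from $E$.} Let $M=(\Psi_{i-j})_{i,j\in KB}$. This matrix is positive semidefinite, because $\widehat\Psi\ge0$. By \eqref{eq:admissible},
$$\operatorname{tr}M=|KB|\,\frac{25\dim E}{|B|}\le\frac{400\,d\,|B|}{KL}=o\Big(\frac{|B|}K\Big).$$
Let $W\subset\C^{KB}$ be spanned by the eigenvectors of $M$ with eigenvalue greater than $1/2$. Then $\dim W\le2\operatorname{tr}M=o(|B|/K)$. Since $m\le K$, Lemma \ref{lem:pigeon} with $t=4m$ gives a sign polynomial $F$ on $B$ with $\|P_WF\|_2\le e^{-4m}$. We fix one such $F$ for each possible $E$, and let $\mathcal F$ be the set of these polynomials.

As $2m+1\le K$, the coefficient vector of $F\Psi^m$ is $M^mF$. Using $\|M\|\le25$ we obtain
$$\|F\Psi^m\|_2\le25^me^{-4m}+2^{-m}\|F\|_2\le2^{1-m}|B|^{1/2}.$$
With \eqref{eq:Fy} and \eqref{eq:majorant}, this yields
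$$\|Fy\|_{(K-2m-2)}\le3|B|\,2^{-m}\le\exp(-(\log L)^4).$$
The lemma follows, because $K-2m-2\ge K/2$.
\end{proof}

Once the sequence is this small, we can afford to apply Lemma \ref{lem:pigeon} directly. Let $B_0$ consist of the $\lceil13gL/(\log L)^2\rceil$ smallest elements of $B$, and let $R=\lceil2(\log L)^2\rceil$.

\begin{lemma}\label{lem:double}
Let $v=Gy$ with $G\in\Z[z,z^{-1}]$. Suppose that $h>R$, $s\ge(\log L)^4$ and $\|v\|_{(h)}\le e^{-s}$. Then $\|F^Rv\|_{(h-R)}\le e^{-2s}$ for some sign polynomial $F$ on $B_0$.
\end{lemma}

\begin{proof}
Let $V=V_h(v)$ and $t=s/(\log L)^2$. By Lemma \ref{lem:rank} we have $3t\dim V<|B_0|$. So Lemma \ref{lem:pigeon} gives a sign polynomial $F$ on $B_0$ with $\|P_VF\|_2\le e^{-t}$.

Since $(Fv)[j]=\sum_aF_av[j+a]$, induction shows that $V_{h-i}(F^iv)\subset V$ for $0\le i\le R$. Hence, for $j\in(h-i)B$,
$$(F^{i+1}v)(j)=\langle F,(F^iv)[j]\rangle=\langle P_VF,(F^iv)[j]\rangle .$$
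For $i<R$ this gives
$$\|F^{i+1}v\|_{(h-i-1)}\le|B|^{1/2}e^{-t}\|F^iv\|_{(h-i)}\le e^{-t/2}\|F^iv\|_{(h-i)}.$$
The result follows, because $Rt/2\ge s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:list}]
Apply Lemma \ref{lem:first}, and then apply Lemma \ref{lem:double} a total of $r=\lceil2\log L\rceil$ times. We have $\lfloor K/2\rfloor-rR\ge2g$ and $2^r(\log L)^4>2L$. So we obtain
\begin{equation}\label{eq:G}
G=F_0F_1^R\cdots F_r^R\quad\text{with}\quad\|Gy\|_{(2g)}<e^{-2L}\le1/q,
\end{equation}
where $F_0\in\mathcal F$ and $F_1,\dots,F_r$ are sign polynomials on $B_0$. The values of $Gy$ lie in $q^{-1}\Z$, so $Gy$ vanishes on the sumset $(2g)B$. Let $a$ be the least positive element of $B$. Since $Gy\equiv\Delta\,Gc\bmod1$, we conclude that
$$\Delta\cdot(Gc)(ia)\in\Z\qquad(0\le i<2g).$$

We check that these $2g$ integers $(Gc)(ia)$ are not all zero. In the notation of Lemma \ref{lem:algebra},
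$$(Gc)(j)=q_0\sum_\lambda\alpha_\lambda\,(2-\lambda-\lambda^{-1})^{t_0}\,G(\lambda)\,\lambda^j .$$
A sign polynomial has no zero of modulus greater than $2$. So by Lemma \ref{lem:algebra}, at least one term in this sum is non-zero. The numbers $\lambda^a$ are distinct by (A1), and the claim follows from the Vandermonde determinant.

Let $\mathcal G(B)$ be the set of all non-zero values $(Gc)(ia)$, where $0\le i<2g$ and $G$ ranges over all products of the form in \eqref{eq:G}. It has at most $2g|\mathcal F|\,3^{r|B_0|}=e^{O(\Theta)}$ elements. Each such $G$ is supported on $KB\subset[-J,J]$ and has $\ell^1$ norm at most $(3J)^K$. Therefore every element of $\mathcal G(B)$ has absolute value $e^{O(J)}$.
\end{proof}

\subsection{The measures attached to a bad integer}

Fix a bad integer $N$ and a corresponding time $H\ge L^{1+\delta/2}$. For a unit vector $\psi\in\cH_N$ and $w\in\Z^{2g}$ let
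$$\mu(w)=\max_{\vartheta\in\T}\Big|\frac1H\sum_{i=1}^He(-i\vartheta)\langle T_N(wA^i)\psi,\psi\rangle\Big| .$$
The numerical radius of an operator is at least half its norm, so we can fix $\psi$ with $\mu(n)\ge\epsilon/4$. The next lemma is the only place in this section where the relations \eqref{eq:weyl} are used.

\begin{lemma}\label{lem:phase}
For every $w\in\Z^{2g}$ there is a probability measure $\sigma_w$ on $\T$ such that, for all $j\in\Z$:
\begin{enumerate}
\item $\widehat\sigma_w(j)=e\big(-\omega(w,wA^j)/N\big)\,|\widehat\sigma_w(j)|$;
\item $|\widehat\sigma_w(j)|\le\big(\mu(w(A^j-1))+|j|/H\big)^2$;
\item $\sigma_w(\{\xi:\|\xi\|_\T\le2L^{-1-\delta/4}\})\ge\mu(w)^4-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_i=T_N(wA^i)\psi$ for $1\le i\le H$, and $v_i=0$ otherwise. Define a probability measure by
$$d\nu_w(\xi)=\frac1H\Big\|\sum_ie(-i\xi)v_i\Big\|^2d\xi .$$
By \eqref{eq:weyl} and the invariance of $\omega$,
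$$\widehat\nu_w(j)=\frac1H\sum_i\langle v_{i+j},v_i\rangle=e\Big(-\frac{\omega(w,wA^j)}{2N}\Big)\frac1H\sum_{1\le i,\,i+j\le H}\langle T_N(w(A^j-1)A^i)\psi,\psi\rangle .$$
Replacing $w$ by $-w$ leaves the exponential factor unchanged and conjugates the sum. So the measure $\sigma_w=\nu_w*\nu_{-w}$ satisfies
$$\widehat\sigma_w(j)=e\big(-\omega(w,wA^j)/N\big)\,|\widehat\nu_w(j)|^2 .$$
This proves Statement 1. Statement 2 follows on completing the sum to $1\le i\le H$.

Let $\vartheta$ attain the maximum in $\mu(w)$, and let $h=\lfloor L^{1+\delta/3}\rfloor$. Expanding the squares gives
$$\int\Big|\frac1h\sum_{a=1}^he(a(\xi-\vartheta))\Big|^2d\nu_w(\xi)=\frac1H\sum_i\Big\|\frac1h\sum_{a=1}^he(-(i+a)\vartheta)v_{i+a}\Big\|^2 .$$
The right side has at most $H+h$ non-zero terms. By the Cauchy--Schwarz inequality it is at least
$$\frac1{H(H+h)}\Big\|\sum_ie(-i\vartheta)v_i\Big\|^2\ge\frac H{H+h}\,\mu(w)^2=\mu(w)^2-o(1).$$
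The integrand on the left is at most $1$, and is $o(1)$ when $\|\xi-\vartheta\|_\T>L^{-1-\delta/4}$. So $\nu_w$ has mass at least $\mu(w)^2-o(1)$ within distance $L^{-1-\delta/4}$ of $\vartheta$. The same holds for $\nu_{-w}$ and $-\vartheta$. Convolving the two measures proves Statement 3.
\end{proof}

Since $KJ=L^{1+o(1)}$, Statement 3 has the following consequence. For any list of at most $2^g$ vectors $w$, the convolution $\sigma$ of the measures $\sigma_w$ satisfies
\begin{equation}\label{eq:mass}
\sigma(\Omega)\ge\prod_w\mu(w)^4-o(1).
\end{equation}

\begin{lemma}\label{lem:shifts}
There is a shift vector such that the convolution $\sigma$ of the measures $\sigma_{w_I}$, $I\subset\{1,\dots,g\}$, satisfies $\sigma(\Omega)\ge\kappa$.
\end{lemma}

\begin{proof}
We choose $s_1,\dots,s_g$ in turn so that
\begin{equation}\label{eq:induct}
\prod_{I\subset\{1,\dots,i\}}\mu(w_I)^4\ge\kappa_i .
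\end{equation}
For $i=0$ this holds because $\mu(n)\ge\epsilon/4$. Suppose that it holds for $i-1$, and let $\sigma'$ be the convolution of the $\sigma_{w_I}$ with $I\subset\{1,\dots,i-1\}$. Put $v=1$ if $i<g$, and $v=u$ if $i=g$. By \eqref{eq:mass},
$$\kappa_{i-1}-o(1)\le\int\Big|\frac1{h_*}\sum_{a=1}^{h_*}e(av\xi)\Big|^2d\sigma'(\xi)\le\frac1{h_*}+\max_{1\le a<h_*}|\widehat{\sigma'}(av)| .$$
As $1/h_*\le\kappa_{i-1}/4$, there is $s_i=av$ with $1\le a<h_*$ and $|\widehat{\sigma'}(s_i)|\ge\kappa_{i-1}/2$. Statement 2 of Lemma \ref{lem:phase} now gives
$$\prod_{I\subset\{1,\dots,i-1\}}\mu(w_{I\cup\{i\}})^2\ge\kappa_{i-1}/3 .$$
This proves \eqref{eq:induct} for $i$. The lemma follows from the case $i=g$ and \eqref{eq:mass}.
\end{proof}

\subsection{Counting the bad integers}

To each bad $N$ we attach a \emph{record}, consisting of:
\begin{enumerate}
\item a shift vector given by Lemma \ref{lem:shifts};
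\item for each $I\subset\{1,\dots,g\}$, a function in $\mathcal P$ that approximates $\widehat\sigma_{w_I}$ as in Lemma \ref{lem:sample};
\item a set $B\in\mathcal B$ given by Lemma \ref{lem:bohr} for the measure $\sigma$ of Lemma \ref{lem:shifts};
\item the set $Z_0=KB\cap Z$, with $Z$ as in Lemma \ref{lem:bohr}, and for each $j\in Z_0$ the integer $\lfloor L\{c(j)/N\}\rfloor$, where $\{\cdot\}$ is the fractional part.
\end{enumerate}
Since $|Z_0|\le L/K$, there are $\exp(O(L\log L/K))$ possibilities for the last item. So there are $e^{O(\Theta)}$ records in all.

Let $N$ and $N'$ be bad integers with the same record, and put $\Delta=1/N-1/N'$. This rational number has denominator at most $x^2$. We claim that it satisfies \eqref{eq:small}.

If $j\in Z_0$, the last item of the record gives $\|\Delta c(j)\|_\T\le1/L$, which suffices. Now let $j\in KB\setminus Z_0$. For each of the two moduli we have $\prod_I|\widehat\sigma_{w_I}(j)|=|\widehat\sigma(j)|\ge\kappa/4$, so every factor is at least $\kappa/4$. By the second item of the record, the values of $\widehat\sigma_{w_I}(j)$ for $N$ and for $N'$ differ by at most $2L^{-1/2}(\log L)^2$. Their arguments therefore differ by $O(L^{-1/2}(\log L)^2)$. By Statement 1 of Lemma \ref{lem:phase}, this means that
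$$\|\Delta\,\omega(w_I,w_IA^j)\|_\T\ll L^{-1/2}(\log L)^2\quad\text{for all }I .$$
Lemma \ref{lem:amplify} gives $\|\Delta c(j)\|_\T\le L^{-1/2-\beta}$, which proves the claim.

By Proposition \ref{prop:list} there is $b\in\mathcal G(B)$ with $b/N-b/N'\in\Z$. Multiplying by $N'$ shows that
$$N\mid bN'.$$
Fix one representative $N'$ for each record that occurs. Every bad $N$ with that record divides one of the $e^{O(\Theta)}$ non-zero integers $bN'$, and each of these has absolute value $e^{O(J)}$. By Lemma \ref{lem:divisor}, a record is shared by $e^{O(\Theta)}$ bad integers. Summing over the records, there are $e^{O(\Theta)}$ bad integers, and Theorem \ref{thm:main} is proved. \qed

\section{Applications to quasimodes and perturbations}\label{sec:quasi}

Theorem \ref{thm:main} needs only a time slightly longer than $\log N$. Its consequences therefore extend beyond exact eigenfunctions.

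\begin{thm}\label{thm:quasi}
Let $A$ and $\cE$ be as in Statement 1 of Theorem \ref{thm:que}. Fix $\delta>0$ and $f\in C^\infty(\T^{2g})$. Let $\psi_N\in\cH_N$ be unit vectors, and let $N\to\infty$ outside $\cE$.
\begin{enumerate}
\item If $H_N\ge(\log N)^{1+\delta}$, then
$$\frac1{H_N}\sum_{i=1}^{H_N}\langle\Op_N(f)U_N^i\psi_N,U_N^i\psi_N\rangle\to\int_{\T^{2g}}f .$$
\item If $\|U_N\psi_N-z_N\psi_N\|\le(\log N)^{-1-\delta}$ for some $z_N$ of modulus one, then
$$\langle\Op_N(f)\psi_N,\psi_N\rangle\to\int_{\T^{2g}}f .$$
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:egorov}, the two sides in Statement 1 differ by at most $\sum_{n\ne0}|\widehat f(n)|\cA_N(n,H_N)$. This tends to zero by \eqref{eq:good}. For Statement 2, take $H_N=\lceil(\log N)^{1+\delta/2}\rceil$. Uniformly for $i\le H_N$ we have
$$\|U_N^i\psi_N-z_N^i\psi_N\|\le H_N(\log N)^{-1-\delta}=o(1).$$
So the average in Statement 1 equals $\langle\Op_N(f)\psi_N,\psi_N\rangle+o(1)$, and we apply Statement 1 with $\delta/2$ in place of $\delta$.
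\end{proof}

In particular, let $\widetilde U_N$ be any unitary operators with $\|\widetilde U_N-U_N\|\le(\log N)^{-1-\delta}$. By Statement 2, all their eigenfunctions equidistribute as $N\to\infty$ outside $\cE$. The set $\cE$ does not depend on the perturbation.

\end{document}
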